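# Centrally symmetric tangent sections: a proof of the Barker–Larman conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barker and Larman conjectured in 2001 that a convex body in $\mathbb R^n$, $n\ge3$, is an ellipsoid if every hyperplane supporting a fixed convex body in its interior cuts it in a centrally symmetric set. We prove the conjecture in every dimension. No smoothness, strict convexity or symmetry is assumed of either body.

## 1. Introduction

**Theorem.** *Let $n\ge3$, let $K\subset\mathbb R^n$ be a convex body, and let $L\subset\operatorname{int}K$ be a compact convex set with more than one point. If $K\cap H$ is centrally symmetric for every supporting hyperplane $H$ of $L$, then $K$ is an ellipsoid.*

When $L$ is a convex body, this is the conjecture of Barker and Larman [3]. It is listed as open in [12, §2]; see also the survey [11]. It is distinct from their problem on volumes of sections.

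### Previous results

- The false centre theorem of Aitchison, Petty and Rogers [1] and Larman [7] treats a single point $L$ that is not a centre of $K$.
- Olovyanishnikov [10] proved that *the Theorem holds if $L$ is a convex body and the centre of each section belongs to $L$*. We use this result once.
- Bianchi and Gruber [4] proved the conclusion when all the sections are ellipsoids. They also posed a conjecture for general continuous families of hyperplanes, which we do not address.
- Montejano and Morales-Amaya [8] treated centrally symmetric $K\subset\mathbb R^3$ and certain families of planes.
- Morales-Amaya [9] proved the conjecture when $K$ is centrally symmetric and strictly convex, and $L$ is a ball that misses the centre and is not too close to $\partial K$.

To my knowledge, the conjecture was open even for smooth $K\subset\mathbb R^3$ and a ball $L$.

The statement has no local version. For any even concave $f$, the plane $x_1=ax_3+1/a$ cuts the convex surface $x_1^2+x_2^2=f(x_3)+2x_3$ in the symmetric curve $x_2^2=f(x_3)-a^2x_3^2-a^{-2}$. These planes and their rotations about the axis support a paraboloid.

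### Method

The idea of seeking an infinitesimal identity comes from the two-point rigidity theorem of Carrero, Quaas and Zuniga [5, Theorem 5.3]. They pair a test with its mirror image to get an exact balance, and vary the test to get an infinitesimal identity. They then contract that identity with the natural metric.

Our comparison of opposite points of a section resembles this scheme. It gives the balance (2) and its contraction (9). Unlike in [5], an error term remains, caused by the offset between the centre and the point of tangency. We control it by following the planes that cut off a fixed volume (Sections 3 and 4) and by an energy estimate (Section 5). This produces a piece of a quadric in $\partial K$, which Section 6 continues to the whole boundary.

The use of tangent vector fields to study linearly equivalent sections is in the spirit of Ivanov [6]. Standard facts on $BV$ functions are taken from [2, Chapter 3].

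### Reduction to $n=3$

The hypothesis passes to the orthogonal projections of $K$ and $L$ onto any three-dimensional subspace in which $L$ does not project to a point. These subspaces are dense. So the case $n=3$ shows that all three-dimensional projections of $K$ are ellipsoids. Then the odd part of the support function $h_K$ is linear, and the square of its even part satisfies the parallelogram law. Hence $K$ is an ellipsoid. From now on $n=3$.

## 2. The balance identity

Let $\gamma$ bound an origin-symmetric planar convex body. Write $\theta(y)$ for the gradient of its norm at $y\in\gamma$. It exists almost everywhere, is odd, and satisfies $\theta\cdot y=1$. Let $\mathcal L$ be the space of functions $\theta\cdot\Lambda y$ on $\gamma$, with $\Lambda$ linear.

**Lemma 1.** *If $\theta\cdot\Lambda y=0$ a.e. for some $\Lambda\ne0$, then $\gamma$ is an ellipse.*

*Proof.* The norm is invariant under $e^{t\Lambda}$. This group is therefore bounded, hence conjugate to the rotation group. ∎

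Let $h=h_L$ and $H_u=\{x:x\cdot u=h(u)\}$ for $u\in S^2$. Let $c(u)$ be the centre of $K\cap H_u$. In $u^\perp=T_uS^2$ put
$$B_u=(K\cap H_u)-c(u),\qquad \gamma_u=\partial B_u,\qquad F_u=(L\cap H_u)-c(u).$$
Let $A$ be the area of $B_u$, and let $I=A^{-1}\int_{B_u}y\otimes y\,dy$.

The sections contain discs of a fixed radius and are Lipschitz in $u$ for the Hausdorff metric. So $c,A,I$ are Lipschitz, and $I$ is uniformly positive definite. We compare tangent planes along curves by parallel transport. Let $J$ be rotation by a right angle and $[a,b]=Ja\cdot b$.

For almost every $u$, the face $L\cap H_u$ is a single point $p=\nabla h$. Put $q=p-c$. This is a $BV$ vector field on $S^2$, with covariant derivative
$$\nabla q=P-M.$$
Here $P$ is a measure with values in positive semidefinite symmetric matrices, because $h$ is convex, and $M$ is the tangential part of $Dc$. The cap volume $V(u)=\operatorname{vol}(K\cap\{x\cdot u\ge h(u)\})$ is Lipschitz, and
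$$\nabla V=-Aq$$
wherever $p$ is defined.

Fix $u$ and a point $y\in\gamma_u$ where $\theta$ exists. The outer normals of $K$ at $c+y$ are the positive multiples of $\theta+ru$, with $r$ in an interval $[s(y)-j(y),s(y)+j(y)]$. The functions $s$ and $j\ge0$ are bounded uniformly in $u$. Write $s=\sigma+\tau$, with $\sigma$ even and $\tau$ odd.

Let $k$ be the support function of $F_u$, and move $u$ with initial velocity $a\in u^\perp$. The height of the plane above $c+y$ changes at rate $k(a)-a\cdot y$. Let $m_a$ be the tangential velocity of $c$. Let $v_a(y)$ be the logarithmic derivative of the radial function of $B_u$ in direction $y$. At first both are one-sided limits along a subsequence.

The boundary point $c+y$ has velocity $m_a+v_ay+(k(a)-a\cdot y)u$, which lies on the boundary of the tangent cone of $K$. Thus
$$v_a(y)=s(y)\,(a\cdot y-k(a))-j(y)\,|a\cdot y-k(a)|-\theta\cdot m_a.\tag1$$
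The sections stay symmetric, so $v_a(y)=v_a(-y)$. This is the balance
$$\sigma\,(a\cdot y)-\tau\,k(a)-\tfrac12j(y)|a\cdot y-k(a)|+\tfrac12j(-y)|a\cdot y+k(a)|=\theta\cdot m_a.\tag2$$
It determines $m_a$, so no subsequence was needed.

**Lemma 2.** *If $F_u\neq\{0\}$, then $j=0$ a.e. on $\gamma_u$.*

*Proof.* Regard (2) as an identity in $a$ on the unit circle. Two values of $y$ with independent $\theta$ show that $m_a$, like $k$, is differentiable outside a countable set $\mathcal N$.

For all but at most two $y$, some supporting line of $F_u$ through $y$ misses $0$. Its unit normal $a$ satisfies $a\cdot y=k(a)\ne0$. Suppose $a\notin\mathcal N$. Then $a\cdot y-k(a)$ has a simple zero there, since $y\notin F_u$. All terms of (2) except the one containing $j(y)$ are differentiable at $a$, so $j(y)=0$. Each $a\in\mathcal N$ accounts for at most two $y$. ∎

Normal cones are upper semicontinuous. Hence, at any $u$ with $F_u\neq\{0\}$, the functions $\theta,\sigma,\tau$ depend continuously on $u$, in the sense of bounded a.e. convergence in the direction of $y$.

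Let $\mathcal R$ be the set where $p$ is defined and $q\ne0$. On $\mathcal R$, (2) shows that $m_a=Ma$ is linear in $a$, and
$$\sigma\,(a\cdot y)-\tau\,(a\cdot q)=\theta\cdot Ma,\qquad v_a=\tau\,(a\cdot y)-\sigma\,(a\cdot q).\tag3$$
Taking $a=Jq$, $Jy$ and $y$ in the first identity gives
$$\sigma\,[q,y]=\theta\cdot MJq,\tag4$$
$$v_{Jq}=\tau\,[q,y]=\theta\cdot MJy,\tag5$$
$$v_q=\sigma\,(|y|^2-|q|^2)-\theta\cdot My.\tag6$$

Define
$$\Omega=\{u:\ F_u\ne\{0\},\ \sigma\not\equiv0,\ \gamma_u\text{ is not an ellipse}\}.$$

**Lemma 3.** *The set $\Omega$ is open and contained in $\mathcal R$, and $q$ and $M$ are continuous on it.*

*Proof.* Suppose $u\in\Omega$ and $F_u$ is not a point. Choose $a$ with $k(a)+k(-a)>0$, and add (2) for $a$ and $-a$. This gives $\tau=\theta\cdot e$ for a fixed vector $e$. Then (2) gives $\sigma\,(a\cdot y)=\theta\cdot\tilde Ma$ for all $a$, with $\tilde M$ linear. Taking $a=Jy$ and using Lemma 1, we get $\tilde M=0$. So $\sigma\equiv0$, a contradiction.

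Thus $\Omega\subset\mathcal R$. The rest follows from (3), the continuity just noted, and the upper semicontinuity of $F_u$. ∎

So $h,c,V$ are $C^1$ on $\Omega$, and $\nabla V\neq0$ there.

## 3. A lemma on plane curves

Let $\gamma=\partial B$ be as in Lemma 1. Call a pair $(z,w)$ *admissible* if $z\in\operatorname{int}B\setminus\{0\}$, $w\neq0$, and $\theta\cdot w/[z,y]$ is essentially bounded on $\gamma$. In that case $\gamma$ has a unique supporting line at each point of $\gamma\cap\mathbb Rz$, and this line is parallel to $w$. Put
$$Y_{z,w}(y)=\frac{|y|^2-|z|^2}{[z,y]}\,w.$$
A quadratic form vanishing at $z$ is divisible by $[z,y]$. So replacing $|\cdot|^2$ by another quadratic form that is positive at $z$ only rescales $w$ and adds a linear field. We may therefore change linear coordinates freely.

**Lemma 4.** *The curve $\gamma$ is an ellipse in each of the following cases.*

*(a) $\theta\cdot Y_{z,w}\in\mathcal L$ for one admissible pair.*

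*(b) The functions $\theta\cdot Y_{z,w}$ are congruent modulo $\mathcal L$ for a family of admissible pairs whose points $z$ meet every line through $0$ and stay in a compact subset of $\operatorname{int}B\setminus\{0\}$.*

*Proof of (a).* Choose coordinates $(x,\eta)$ in which $w$ is vertical, $(\pm1,0)\in\gamma$, and $z=(\rho,0)$ with $0<\rho<1$. For some constants $a,b,c,d$, the field
$$\bigl(ax+b\eta,\ (x^2-\rho^2)/\eta+cx+d\eta\bigr)$$
is a.e. tangent to $\gamma$. Let $\eta=f(x)$, $|x|\le1$, be the upper boundary of $B$, and put $\xi=ax+bf$. Then
$$\xi ff'=x^2-\rho^2+cxf+df^2.$$

If $\gamma$ contained a vertical segment, then $a=b=0$ and the right side would vanish identically. The values $x=\pm\rho$ would give $c=d=0$, which is absurd. So $f(\pm1)=0$.

The right side is positive near $\pm1$. Hence $\xi$ is positive near $-1$ and negative near $1$, and so $a<0$. Being linear in $(x,f)$, the function $\xi$ has exactly one zero $x_0\in(-1,1)$.

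Put $\alpha=(\rho^2-1)/a>0$, $\mu=\rho^2/\alpha>0$ and $G=f^2+\alpha(x^2-1)$. Then
$$\tfrac12\xi G'=\mu G+f\lambda,\qquad \lambda=(c+\alpha b)x+(d-\mu)f.$$
On each side of $x_0$ use the parameter $t$ with $dt=dx/\xi$ and $t=0$ at $x=\pm1$. It tends to $+\infty$ at $x_0$, since $\xi$ is Lipschitz there. As $G$ is bounded and vanishes at $t=0$,
$$\int_0^\infty e^{-2\mu t}f\lambda\,dt=0.$$
So the linear function $\lambda$ of $(x,f)$ has a zero inside each of the two arcs. Hence $\lambda\equiv0$, and then $G\equiv0$.

*Proof of (b).* Choose one pair $(z_t,w_t)$ for each line $t$ through $0$. The curve $\gamma$ is $C^1$, since all its supporting lines are unique. Put $\ell_t=[z_t,\cdot\,]$ and $W_t=|z_t|^2w_t$. By hypothesis there are fields $X_t=Y_{z_t,w_t}+\Lambda_ty$ such that every difference $Z_{tt'}=X_t-X_{t'}$ is tangent to $\gamma$. Split $Z_{tt'}=Z_{tt'}^++Z_{tt'}^-$ into homogeneous parts of degrees $\pm1$. Thus
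$$Z^-_{tt'}=W_{t'}/\ell_{t'}-W_t/\ell_t.$$

Let $N$ be the square of the norm of $B$. Define $\tilde N(y)=|y|^2/|z_t|^2$ on the line $t$. The ratio $\tilde N/N$ stays in a compact subset of $(1,\infty)$. We have
$$dN(Z_{tt'}^++NZ_{tt'}^-)=0,\qquad\quad \ell_tX_t=(\tilde N-1)W_t\ \text{ on the line }t.\tag7$$
Suppose that $\gamma$ is not an ellipse.

*Step 1: $N$ is not a rational function.* Otherwise, not being a polynomial, it has a pole along a non-real line $\mathbb Cy_*$. By (7), $dN(Z^-)=-d\log N(Z^+)$ has at most a simple pole there. This forces $[y_*,Z^-(y_*)]=0$. So $\zeta=[y_*,W_t]/[y_*,z_t]$ does not depend on $t$. The real isomorphism $y\mapsto[y_*,y]\in\mathbb C$ then maps $\gamma$ to a curve tangent to the linear field $\omega\mapsto\zeta\omega$. This contradicts Lemma 1.

*Step 2: $\gamma$ lies on a quartic.* Fix two lines, labelled $0$ and $1$. There is a third, labelled $2$, with $[Z^-_{01},Z^-_{02}]\not\equiv0$. Indeed, otherwise the nonzero linear field $\ell_0\ell_1Z^-_{01}$ would be parallel to $W_t$ on every other line $t$, against Lemma 1.

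For $i\in\{1,2\}$ and $t\ne0,i$, put
$$\Psi_{it}=\ell_0\ell_i\ell_t[Z_{0i},Z_{0t}]=\ell_0\ell_i\ell_t\bigl([X_0,X_i]+[X_i,X_t]+[X_t,X_0]\bigr).$$
This is a polynomial with parts of degrees $1,3,5$, and it vanishes on $\gamma$. The linear part of $\Psi_{12}$ is nonzero. Dividing by it and using homogeneity gives
$$N^2-SN+T=0,$$
where $S,T$ are homogeneous rational functions of degrees $2,4$ with a real linear denominator. Put $\Psi=1-S+T$. Since $N$ is not rational, we obtain:

(∗) *A polynomial $G_j+G_{j+2}+G_{j+4}$, with homogeneous parts of the indicated degrees, that vanishes on $\gamma$ equals $G_j\Psi$.*

By (7), on the line $t$,
$$\Psi_{it}=\ell_0\ell_i\,[Z^-_{0i},W_t]\,(1-N)(1-\tilde N).$$
For all but finitely many $t$, the bracket is nonzero for $i=1$ or $i=2$. Discard the exceptional lines and the line where the denominator vanishes. On the remaining lines, (∗) gives
$$S=N+\tilde N,\qquad T=N\tilde N.$$
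So $S$ and $T$ are bounded on the unit circle, and hence are polynomials. The forms $S$, $T$ and $\Delta=S^2-4T=(\tilde N-N)^2$ are positive definite.

Since $N=(S-\sqrt\Delta)/2$ is not rational, $\Delta$ has four simple complex root lines. For the same reason $T$ is not a multiple of $S^2$. So $T$ has a non-real root $y_*$ with $S(y_*)\ne0$.

*Step 3: comparison of two lines.* Take $t\ne t'$ and write $Z=\ell_t\ell_{t'}Z_{tt'}=Z_3+Z_1$, a cubic field plus a linear field. Put $\alpha=[y,Z_3]$ and $\beta=[y,Z_1]$. By (∗), $d\Psi(Z)=G_2\Psi$ for a quadratic form $G_2$. The top-degree part is $dT(Z_3)=G_2T$, so $\alpha$ vanishes at every root of $T$.

Next, $\alpha+\beta S/2$ vanishes at every root of $\Delta$. If $S=0$ there, then $T=0$ and this is clear. Otherwise scale the root so that $S=2$. Since $4\Psi=(2-S)^2-\Delta$, at this point $\Psi=0$ and $4\,d\Psi=-d\Delta$. The kernel of $d\Delta$ is the root line, so $\alpha+\beta=[y,Z]=0$.

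Hence $\alpha+\beta S/2=C\Delta$ for a real constant $C$. Evaluating at $y_*$ shows that the real quadratic form $\beta-2CS$ vanishes there. So
$$\beta-2CS=C'\,|[y_*,y]|^2.$$
On both lines $t$ and $t'$, (7) gives $\alpha=-\tilde N\beta$ and $\beta\neq0$. On these lines, therefore, $\beta=-2C(\tilde N-N)$. Thus $C\ne0$ and $\beta-2CS=-4C\tilde N$ there.

So $\tilde N/|[y_*,y]|^2$ has the same value on any two of the remaining lines. Thus $\tilde N$, and with it $N=S-\tilde N$, agrees with a quadratic form. This contradicts Step 1. ∎

## 4. Planes that cut off a fixed volume

A *leaf* is a component of a level set of $V$ in $\Omega$. Parametrize it by $\dot u=Jq$. Let $E(t):u(0)^\perp\to u(t)^\perp$ solve the covariant equation $\dot E=MJE$ with $E(0)=\mathrm{Id}$. Put $z(t)=E(t)^{-1}q(u(t))$.

**Lemma 5.** *We have $B_{u(t)}=E(t)B_{u(0)}$. Modulo $\mathcal L$, the function*
$$n_t=\bigl(A^{-1}|q|^{-2}v_q\bigr)\big|_{u(t)}\circ E(t)$$
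*on $\gamma_{u(0)}$ is independent of $t$. It is congruent to $\theta\cdot Y_{z(t),w(t)}$ for an admissible pair $(z(t),w(t))$.*

*Proof.* The norm of $E(t)y$ with respect to $B_{u(t)}$ is locally Lipschitz in $(t,y)$. By (5), its $t$-derivative vanishes almost everywhere. This proves the first claim.

Fix $t$. Move $u(0)$ and $u(t)$ along geodesics in their directions $q$, until $V$ has dropped by $\varepsilon$. The initial velocities are $q/(A|q|^2)$. For small $\varepsilon$, the two new points are joined by an arc of a leaf close to the original arc. So their sections are related by a map $E(t)(\mathrm{Id}+\delta_\varepsilon\Lambda_\varepsilon)$, where $0\le\delta_\varepsilon\to0$ and $|\Lambda_\varepsilon|=1$.

Subgradients of the norms converge wherever $\theta$ exists. Comparing radial functions therefore gives, for a.e. $y$,
$$\varepsilon\,(n_t-n_0)(y)=\delta_\varepsilon\,\theta\cdot\Lambda_\varepsilon y+o(\varepsilon+\delta_\varepsilon).$$
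By Lemma 1, $\delta_\varepsilon/\varepsilon$ stays bounded. Passing to a subsequence gives $n_t-n_0\in\mathcal L$.

The last claim follows from (4) and (6), since $\sigma$ is bounded and not identically zero. ∎

**Lemma 6.** *Put $a=Jq$ and $\omega=A\sqrt{\det I}$. For every continuous function $f$,*
$$\int_\Omega f(V)\,\omega\,\frac{a\cdot(P-2M)a}{a\cdot Ia}=0.\tag8$$

Here functions such as $M$ are understood to be multiplied by area measure.

*Proof.* Straighten $V$ by $C^1$ charts and apply the slicing theorem for $BV$ functions [2, §3.11]. On $\Omega$, the measure $A\,\nabla_aq$ is the integral over $v$ of the derivatives of $q$ along the curves $\{V=v\}$. The same holds for total variations. Also $A\,d(\text{area})=dv\,dt$.

*Almost all leaves are closed curves.* The variation of $\log|q|$ along $\{V=v\}\cap\Omega$, integrated over $v$, is at most $\int A\,|\nabla q|<\infty$. So for a.e. $v$, the function $|q|$ has a positive lower bound on each leaf at level $v$.

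Consider such a leaf. The maps $E(t)^{\pm1}$ are bounded, since they map sections to sections. By Lemmas 4(a) and 5, the $L^1$ distance from $n_t$ to $\mathcal L$ is a positive constant. By (6), $\|\sigma\|_{L^1}$ has a positive lower bound on the leaf.

At a limit point of the leaf we therefore have $F_u\neq\{0\}$ and $\sigma\not\equiv0$. The section there is a linear image of $B_{u(0)}$, so it is not an ellipse. Thus the limit point lies in $\Omega$, and the leaf is compact.

*Along a closed leaf, $z$ has no net rotation.* Let $t_*$ be the period. Let $\vartheta(t)$ be the angle of $z(t)$ in the Euclidean structure $I(u(0))^{-1}$. The map $E(t_*)$ is a rotation for this structure, and $z(t+t_*)=E(t_*)^{-1}z(t)$. So $\vartheta(t+t_*)-\vartheta(t)$ is constant. If it were nonzero, $z$ would meet every line through $0$ in a bounded time. This would contradict Lemmas 4(b) and 5. Hence $\oint d\vartheta=0$.

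Finally, $E$ carries $I(u(0))$ to $I(u(t))$, and $E\,dz=\nabla q-Ma\,dt$ along the leaf. Since $a\cdot Ia=\det I\;q\cdot I^{-1}q$,
$$d\vartheta=\sqrt{\det I}\ \frac{a\cdot(\nabla q-Ma\,dt)}{a\cdot Ia}.$$
Multiply by $f(v)$, sum over the leaves at level $v$, and integrate in $v$. The total variation is finite and $\nabla q=P-M$, so we obtain (8). ∎

## 5. Many sections are ellipses

Let $\mathcal E=\{u\in\mathcal R:\ \sigma\not\equiv0,\ \gamma_u\text{ is an ellipse}\}$.

**Proposition 7.** *Either $V$ is constant or $\mathcal E$ has positive area.*

*Proof.* All constants below depend only on $K$ and $L$.

We first contract the balance identity. On $\mathcal R$ put $\Lambda=MJ$. By (5), $\theta\cdot\Lambda y=O(|q|)$. Differentiating $\int_{e^{t\Lambda}B_u}y\otimes y\,dy$ at $t=0$ gives
$$(\operatorname{tr}\Lambda)\,I+\Lambda I+I\Lambda^{\mathsf T}=O(|q|).$$
Taking the trace against $I^{-1}$ gives $4\operatorname{tr}\Lambda=O(|q|)$. So $\Lambda I$ is a multiple of $J$, up to $O(|q|)$. Since $JI^{-1}J^{-1}=I/\det I$,
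$$M=\lambda I+O(|q|)\quad\text{for a scalar }\lambda=\lambda(u).\tag9$$

Suppose that $\mathcal E$ is null. The $BV$ field $X=\omega I^{-1}q$ satisfies
$$\operatorname{div}X=\omega\operatorname{tr}\bigl(I^{-1}(P-M)\bigr)+O(|q|).$$
Since $P\ge0$, we have $\operatorname{tr}(I^{-1}P)\ge(a\cdot Pa)/(a\cdot Ia)$. With (9), this gives
$$\operatorname{div}X\ \ge\ \omega\,\frac{a\cdot(P-2M)a}{a\cdot Ia}-C|q|\qquad\text{on }\Omega.$$

Outside $\Omega$ we claim that $\operatorname{div}X\ge-C|q|$. The singular part is nonnegative. The density of $\nabla q$ vanishes a.e. on $\{q=0\}$. At almost every remaining point, $u\in\mathcal R$ and $\sigma\equiv0$, so $M=O(|q|)$ by (3). This proves the claim.

Test these inequalities with $\chi=(v-V)_+$ and use (8):
$$\int\nabla\chi\cdot X=-\int\chi\operatorname{div}X\le C\int\chi\,|q|.$$
On $\{V<v\}$ we have $\nabla\chi=Aq$. Hence $\int|\nabla\chi|^2\le C\int\chi|\nabla\chi|$, and so $\|\nabla\chi\|_2\le C\|\chi\|_2$.

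If $V$ is not constant, let $v\downarrow\min V$. Then $\chi$ is nonzero but vanishes on a fixed open set. The Sobolev–Poincaré inequality on $S^2$ gives
$$\|\chi\|_2\le C\|\nabla\chi\|_1\le C\,\bigl|\{\min V<V<v\}\bigr|^{1/2}\,\|\chi\|_2 .$$
The area on the right tends to zero, a contradiction. ∎

If $V$ is constant, then $\nabla h=c$ almost everywhere. So $h$ is $C^1$ and $L\cap H_u=\{c(u)\}$ for every $u$. Since $L$ is not a point, it lies in no plane, and is thus a convex body. Olovyanishnikov's theorem finishes this case.

From now on, $\mathcal E$ has positive area.

## 6. From elliptic sections to the ellipsoid

### 6.1. A first piece of a quadric

For $x\in\partial K$, the set $C_x=\{u:x\in H_u\}$ is a convex spherical curve. In particular it is null and has length at most $2\pi$.

Choose $u_0\in\mathcal E$ all of whose neighbourhoods meet $\mathcal E$ in positive area. The convex function $h$ is differentiable at $u_0$. So in a small neighbourhood $U$ of $u_0$, any two planes $H_u,H_{u'}$ meet near $p(u_0)$, inside $\operatorname{int}K$.

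We use the classical patching of conics (compare [4]). Choose independent $u_1,u_2,u_3\in\mathcal E\cap U$ whose planes meet at a point $o\notin\partial K$. Normalize the equations of the three ellipses to have value $1$ at $o$. On each line of intersection, the two relevant equations have the same two roots, so they agree. Hence all three are restrictions of one irreducible quadratic polynomial $Q$. Choose its sign so that $Q<0$ inside these ellipses.

Call $u$ *full* if $\partial K\cap H_u\subset\{Q=0\}$. Suppose $u\in U$, $\gamma_u$ is an ellipse, and $H_u$ avoids the six pairwise intersection points of our three ellipses. Then $\partial K\cap H_u$ contains six zeros of $Q$, so $u$ is full. Fix such a point $u_4\in\mathcal E$.

Near $u_4$ we have $F_u\ne\{0\}$ and $\sigma\not\equiv0$, and $\nabla V$ is close to its nonzero value at $u_4$. So the level set of $V$ through $u_4$ is locally a Lipschitz arc $\Gamma$, tangent to $Jq$ at $u_4$.

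Each point of $\Gamma$ is in $\Omega$ or has an elliptic section. By Lemma 5, an endpoint of a component of $\Gamma\cap\Omega$ cannot have an elliptic section. Since $u_4\notin\Omega$, it follows that $\Gamma\cap\Omega=\emptyset$. After shortening $\Gamma$, all its points are full.

Let $\Sigma$ be the interior of $\partial K\cap\{Q=0\}$ relative to $\partial K$. Take $x=c+y$ on the boundary of the section at $u_4$, with $[q,y]\ne0$. Then $x\cdot u-h(u)$ changes sign along $\Gamma$, and this persists when $x$ is perturbed. Thus $x\in\Sigma$.

It follows that $\nabla Q(c(u_4))\neq0$. Otherwise $\nabla Q(c+y)$ would be odd in $y$, giving $\sigma\equiv0$. So the quadric is not an elliptic cylinder. It is irreducible, and it contains an ellipse and an open piece of a convex surface. It is therefore an ellipsoid, an elliptic paraboloid, a two-sheeted hyperboloid or a cone. We record two consequences.

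- **(Q1)** The quadric contains no pair of distinct parallel lines.
- **(Q2)** If $Q$ has a critical point with negative value, the quadric is an ellipsoid.

By invariance of domain, $\Sigma$ is also open in the quadric near regular points of the latter.

### 6.2. Anchored planes

Call $u$ *anchored* if $Q|_{H_u}$ is strictly convex and $\Sigma\cap H_u$ contains two distinct points symmetric about its minimum point. This is an open condition.

The two points are exposed points of the section, with parallel supporting lines. So the minimum point is $c(u)$, and
$$\nabla Q(c(u))=\kappa(u)\,u.\tag{10}$$
Let $\mathcal A$ be the open set of anchored $u$ with $\kappa\neq0$. It contains $u_4$. Let $\mathcal X\subset\mathcal A$ be the open subset of points that are not full. We will show that $\mathcal X$ is empty.

Write $Q''$ for the Hessian of $Q$. Where $h$ is differentiable in $\mathcal A$, so is $c$. Differentiating (10) and $c\cdot u=h$ gives, for $a,y\in u^\perp$,
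$$y\cdot Q''Dc(a)=\kappa\,(y\cdot a),\qquad Dc(a)=Ma+(q\cdot a)\,u.\tag{11}$$
In particular $Dc$ is injective.

We have $\mathcal X\subset\Omega$. Indeed, a section in $\mathcal X$ contains an arc of the ellipse $\{Q=0\}\cap H_u$ but is not full, so it is not an ellipse. On that arc, $\sigma=\kappa/(y\cdot Q''y)\neq0$. Finally, if $F_u=\{0\}$, then (2) with $a=Jy$ gives $\theta\cdot MJy=0$. As $M\ne0$ by (11), this contradicts Lemma 1.

**Lemma 8.** *On each component of $\mathcal X$, the centres $c(u)$ lie in one plane.*

*Proof.* Let $\mathbf n(u)$ be the unit normal to the image of $Dc$. It is a smooth function of $(u,p)$, hence continuous and locally $BV$. We must show that $D\mathbf n=0$.

At smooth points $x$ of $\partial K$, with unit normal $\nu$, put $e(x)=\nu\times\nabla Q(x)$. Let $u\in\mathcal X\cap C_x$, and write $x=c+y$ and $a=J(y+q)\neq0$. By (3), (10) and (11),
$$(\theta+su)\cdot Dc(a)=\sigma\;a\cdot(y+q)=0,\qquad \nabla Q(x)\cdot Dc(a)=\kappa\;a\cdot(y+q)=0.$$
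The first orthogonality holds for a.e. $y$, hence at every smooth point by continuity. So $e(x)$ is a multiple of $Dc(J(y+q))$. In particular, $e(x)\cdot\mathbf n=0$ along $\mathcal X\cap C_x$.

We differentiate this relation along $C_x$, whose tangent is $J(x-p)$. Let $\mathbf n_\varepsilon$ be mollifications of $\mathbf n$, and let $\varphi\in C_c^\infty(\mathbb R^3\times\mathcal X)$. Integration by parts along $C_x$ gives
$$\int_{\partial K}\Bigl(\int_{C_x}\varphi\;e(x)\cdot d\mathbf n_\varepsilon\Bigr)dx\longrightarrow0.$$
By the coarea formula, the left side equals
$$\int_{\mathcal X}\Bigl(\int_{\partial K\cap H_u}\varphi\;\frac{e(x)\cdot D\mathbf n_\varepsilon(J(x-p))}{|\nu\times u|}\,d\mathcal H^1(x)\Bigr)du.$$
By Lemma 2, the coefficient of $D\mathbf n_\varepsilon$ in the inner integral is continuous in $u$. So we can pass to the measure $D\mathbf n=\mathsf N\,|D\mathbf n|$. Take $\varphi=\varphi_1(x)\varphi_2(u)$, with $\varphi_1$ in a countable dense family. For $|D\mathbf n|$-a.e. $u$, we obtain
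$$e(x)\cdot\mathsf NJ(y-q)=0\quad\text{for a.e. }y\in\gamma_u.$$

Suppose $D\mathbf n\neq0$, and fix such a $u$ at which $\mathsf N$ is nonzero with values in $\mathbf n^\perp$. The bilinear form $\beta(a,b)=Dc(Ja)\cdot\mathsf NJb$ is then nonzero.

Give $u^\perp$ the Euclidean structure $Q''$, and let $r$ be the radial function of $\gamma_u$. It is Lipschitz, and it is not constant because $\gamma_u$ is not an ellipse. At almost every point where $r'\ne0$ we have $e\ne0$, and hence $\beta(y+q,y-q)=0$. This set of points has positive measure and is symmetric under $y\mapsto-y$.

Subtracting the equations for $y$ and $-y$ shows that $\beta$ is symmetric. Adding them gives $b(y)=b(q)$, where $b(y)=\beta(y,y)$ is a nonzero quadratic form. Thus $r$ is locally constant off the closed set $\{y\in\gamma_u:b(y)=b(q)\}$.

If $b(q)=0$, this set is finite and $r$ is constant, a contradiction. So normalize $b(q)=1$. The point $y_0\in\gamma_u$ on the ray through $q$ has $b(y_0)>1$. Let $\gamma_0$ be the centred circle through $y_0$. Starting from $y_0$ in either direction, $\gamma_u$ follows $\gamma_0$ at least until $b=1$.

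If $b\ge1$ on $\gamma_0$, the two curves already share a half circle. Otherwise $b$ decreases through $1$ with nonzero derivative at the first crossing. By convexity, $\gamma_u$ lies inside the tangent line of $\gamma_0$ at that point. So $b<1$ on $\gamma_u$ just beyond it, and $\gamma_u$ follows $\gamma_0$ up to the next crossing. Again the curves share a half circle.

By symmetry $\gamma_u=\gamma_0$, a contradiction. ∎

**Lemma 9.** *The set $\mathcal X$ is empty.*

*Proof.* Let $\mathcal X_0$ be a component, with centres in the plane $\Pi$. By (11), $O=c(\mathcal X_0)$ is a bounded open subset of $\Pi$. Also by (11), $\Pi\ne H_u$ for $u\in\mathcal X_0$, because $q\ne0$. The plane with centre $c\in O$ is
$$H(c)=\{x:\nabla Q(c)\cdot(x-c)=0\}.$$

*Coordinates.* Choose affine coordinates with $0\in O$, $\Pi=\{x_3=0\}$, $H(0)=\{x_1=0\}$ and
$$Q=x_2^2+\alpha x_1^2+2\beta x_1x_3+\delta_0x_3^2+2x_1+Q(0).$$
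On $O$, the function $\nabla Q(c)\cdot c$ equals $\pm h(\pm\nabla Q(c))$, with the sign of $\kappa$. So it is locally convex or locally concave. Its quadratic part is $2(x_2^2+\alpha x_1^2)$. Hence $\alpha\ge0$.

Let $\Phi_t$ be the affine flow of $(\partial_2Q)\partial_1-(\partial_1Q)\partial_2$. It preserves $Q$ and $x_3$. For $s\ge0$ put
$$c_{s,t}=\Phi_t(s,0,0),\qquad H_{s,t}=H(c_{s,t})=\Phi_tH_{s,0}.$$
The plane $H_{s,0}$ is $x_1=s-\beta s\,x_3/(1+\alpha s)$. Use $(x_2,x_3)$ as coordinates on it, and carry them to $H_{s,t}$ by $\Phi_t$. Then
$$Q|_{H_{s,t}}=x_2^2+\psi(s)+\delta(s)x_3^2,\qquad \psi'=2(1+\alpha s),\qquad \delta'=-\frac{2\beta^2}{(1+\alpha s)^3}.$$
When $c_{s,t}\in O$, the point of tangency $p$ is the envelope point of these planes. Differentiating $\nabla Q(c)\cdot(x-c)$ in $c\in\Pi$ shows that $\beta\ne0$ and
$$p=(0,\zeta(s)),\qquad \zeta(s)=(1+\alpha s)^2/\beta.$$

*Following boundary points.* For numbers $r,z$ put $f(s)=r-\psi(s)-\delta(s)z^2$. Say that $(r,z)$ is *present* at $(s,t)$ if $f(s)>0$ and the points
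$$x^\pm(s,t)=\pm\bigl(\sqrt{f(s)},z\bigr)\in H_{s,t}$$
lie on $\partial K$. Both points have $Q=r$.

Presence is an open condition where $c_{s,t}\in O$. Indeed, for nearby $(s',t')$, the midpoint $\tilde c$ of $x^-(s,t)$ and $x^+(s',t')$ lies in $O$. The two points have the same value of $Q$, so both lie in $H(\tilde c)$. The symmetry of that section gives $x^+(s',t')\in\partial K$. The symmetry of the section by $H_{s',t'}$ then gives $x^-(s',t')\in\partial K$.

Moreover, $f$ cannot approach zero as $s$ increases. If $|z|\ge|\zeta(s)|$, then $f'=\psi'\,(z^2/\zeta^2-1)\ge0$. If $|z|<|\zeta(s)|$, the point $(0,z)$ lies between $p$ and $2c-p$. It is then at distance at least $\operatorname{dist}(L,\partial K)$ from the boundary of the section. So $f$ has a positive lower bound, uniformly for bounded $t$.

*Contradiction.* Fix $t_0>0$ with $c_{0,t}\in O$ for $|t|\le t_0$. Consider the regions
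$$D_\lambda=\{|t|\le t_0,\ 0\le s\le\lambda(t_0^2-t^2)\}.$$
Since $O$ is bounded and open, there is a first $\lambda>0$ for which $c_{s_1,t_1}\notin O$ at some point of $D_\lambda$. This point lies on the bounding parabola, with $|t_1|<t_0$. By the preceding paragraphs and continuity, any pair present at $(0,0)$ is present on all of $D_\lambda$. Also $H_{s_1,t_1}=H_{u_*}$ for some $u_*\in\overline{\mathcal X_0}$.

Some pair with $r\ne0$ is present at $(0,0)$, so $u_*$ is not full. The pairs $(0,z)$ are present at $(0,0)$ for all $z$ in an open interval. We have $\delta(s_1)\ge0$, and equality would put the parallel lines $x_2=\pm\sqrt{f(s_1)}$ on the quadric. By (Q1), $Q|_{H_{u_*}}$ is strictly convex.

Near $(s_1,t_1)$, the centre is thus a smooth function of the plane. So the planes move with nonzero velocity along the parabola. Their normal velocity is a nonzero affine function on $H_{u_*}$. For all but finitely many $z$ in our interval, it vanishes at neither of the points $x^\pm$ with $r=0$. Near these two points, the moving arcs sweep out open pieces of the quadric inside $\partial K$. So both points lie in $\Sigma$.

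Hence $u_*$ is anchored, and $\kappa(u_*)\ne0$ because $1+\alpha s_1>0$. So $u_*\in\mathcal X_0$ and $c_{s_1,t_1}\in O$, a contradiction. ∎

### 6.3. End of the proof

By Lemma 9, every $u\in\overline{\mathcal A}$ is full. If $\mathcal A=S^2$, then $\partial K\subset\{Q=0\}$, and $K$ is an ellipsoid.

Otherwise let $u\in\partial\mathcal A$ lie on the boundary of an open disc contained in $\mathcal A$. Such points are dense in $\partial\mathcal A$. The nonzero convex quadratic $Q|_{H_u}$ vanishes on the boundary of the section, so it is strictly convex.

Let $a$ be tangent to the disc at $u$, and let $x=c+y$ maximize $a\cdot y$ on the section. Then $a\cdot y>k(a)\ge-k(-a)$. So the function $u'\mapsto x\cdot u'-h(u')$ has a positive derivative at $u$ in direction $a$, and a negative one in direction $-a$. It takes both signs in the disc, and this persists when $x$ is perturbed. Hence $x\in\Sigma$, and likewise $c-y\in\Sigma$.

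So $u$ is anchored. As $u\notin\mathcal A$, we have $\nabla Q(c(u))=0$. By (Q2), the quadric is an ellipsoid. Take its centre as the origin.

For anchored $u$, we now have $\kappa=0$ exactly when $h(u)=0$. By density, $h=0$ on $\partial\mathcal A$. So $\mathcal A$ is a union of components of $\{h\ne0\}\subset S^2$.

Since $\{h\le0\}$ is a convex cone, the set $\{h\ne0\}$ is either connected or has two components with a common boundary. In the second case, a neighbourhood of an anchored boundary point meets both components. Hence $\mathcal A=\{h\neq0\}$.

Finally, the supporting planes of $L$ through a point $x\in\partial K$ have only $x$ in common, unless $L$ is a segment collinear with $x$. So all but finitely many $x\in\partial K$ lie on a plane $H_u$ with $h(u)\ne0$. Therefore $\partial K\subset\{Q=0\}$, and $K$ is an ellipsoid. ∎
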